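\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\Flat}{Flat}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Murphy's Law for Flat Connections on a Fixed Vector Bundle}
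\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flat connections on a vector bundle over a smooth projective variety form an affine scheme of finite type. We determine which schemes occur, up to a factor of affine space: all of them do, and already on any product of two curves of genus at least two. The bundles that we construct always carry a connection. Thus the flat connections on a bundle with vanishing Atiyah class can have arbitrary singularities and the homotopy type of any finite complex, and they can fail to exist. In a family of such bundles, the members admitting a flat connection can form any constructible set. Over the complex numbers the bound on the genus is sharp.

\emph{MSC class}: 14J60, 14D20, 32L05, 53C05.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Flat connections link the algebraic geometry of a projective manifold to its fundamental group. If one fixes the underlying vector bundle $E$, the first obstruction to finding one is linear. It is the Atiyah class~\cite{At}, which vanishes exactly when $E$ has a holomorphic connection. In that case the connections form an affine space $\Conn(E)$, and the flat ones form a closed subscheme
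\[
\Flat(E)\subset \Conn(E),
\]
cut out by the quadratic equations for the vanishing of the curvature. This paper is about the scheme $\Flat(E)$.

The classical results all point to a simple picture.
\begin{itemize}
\item On a curve, $\Flat(E)=\Conn(E)$ is an affine space. By Weil's theorem~\cite{We,At}, it is nonempty exactly when every indecomposable summand of $E$ has degree zero.
\item If $E$ is trivial, then $\Flat(E)$ is a cone, and so is contractible.
\item If $E$ is semistable with vanishing Chern classes, then $\Flat(E)$ is nonempty, by Simpson~\cite{Si}.
\end{itemize}
Atiyah asked whether, on a compact K\"ahler manifold, $\Flat(E)$ is nonempty whenever $\Conn(E)$ is. Biswas~\cite{Bi96,Bi98} obtained positive answers under assumptions on the tangent bundle, and Biswas and Dumitrescu~\cite{BD} did so on Calabi--Yau manifolds. Nonemptiness is the coarsest property of a scheme, and behind Atiyah's question lies a broader one: what restrictions does $\Flat(E)$ obey? We show that, up to a factor of affine space, it obeys none.

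\begin{Thm}\label{Thm:main}
Let $C_1$ and $C_2$ be smooth projective geometrically connected curves of genus at least $2$ over a field $k$, each with infinitely many $k$-points. For every affine $k$-scheme $Y$ of finite type, there are a vector bundle $E$ on $C_1\times C_2$ admitting a connection, an integer $m$, and an isomorphism of $k$-schemes
\[
\Flat(E)\cong Y\times \A^m .
\]
\end{Thm}

The field may be any algebraically closed field, in any characteristic. It may also be $\mathbb R$ or $\mathbb Q_p$, provided that each curve has a rational point. The affine factor cannot be avoided, since global $1$-forms act freely on $\Flat(E)$ by translation. The case $Y=\emptyset$ gives a negative answer to Atiyah's question. The general case is a global form of Murphy's law in the sense of Vakil~\cite{Va}: the whole scheme $Y$ is realized, not only its singularities, and the surface does not depend on $Y$.

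The hypothesis on the genus is optimal.

\begin{Thm}\label{Thm:low}
Let $C_1$ and $C_2$ be smooth complex projective curves, one of which has genus at most $1$. If a vector bundle $E$ on $C_1\times C_2$ admits a connection, then $\Flat(E)(\C)$ is nonempty and contractible.
\end{Thm}

Our construction also works in families. It shows that the existence of a flat connection can be as complicated as any algebraic condition, in contrast with Weil's criterion on curves.

\begin{Thm}\label{Thm:family}
Let $k$ be algebraically closed, let $C_1,C_2$ be as in Theorem~\ref{Thm:main}, and let $Z\subset\A^d$ be a constructible set. There is a vector bundle on $C_1\times C_2\times\A^d$ whose restrictions $E_t$, for $t\in k^d$, all admit connections, and such that $E_t$ admits a flat connection if and only if $t\in Z$.
\end{Thm}

Here is the plan of the proof. A connection on a trivial bundle $V\otimes\cO$ over $C_1\times C_2$ has the form $d+A_1+A_2$, where $A_i$ is a matrix of $1$-forms on $C_i$. It is flat when the coefficients of $A_1$ commute with those of $A_2$. We proceed in three steps.
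\begin{itemize}
\item On a curve, we embed $V\otimes\cO$ in an unstable bundle $F$ in such a way that $d+A$ extends to $F$ exactly when $A$ satisfies one prescribed linear equation. The equation may be inhomogeneous. This is possible because the derivative of a section at one of its zeros does not depend on the connection.
\item We present $Y$ as the scheme of commuting pairs of matrices subject to equations of this type. All these pairs are conjugate to a single one.
\item On the surface, we attach the bundles $F$ to $V\otimes\cO$, each by an extension class taken along the other curve. Every connection on the resulting bundle $E$ then satisfies the prescribed equations. The conjugacy in the second step shows that the remaining parameters form a trivial affine bundle over $Y$.
\end{itemize}

Section~\ref{Sec:curves} fixes the notation and carries out the first step. Section~\ref{Sec:surface} contains the other two steps and the proofs of the three theorems. In Section~\ref{Sec:final} we discuss related work and some questions that remain.

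\section{Atiyah classes and connections on curves}\label{Sec:curves}

\subsection{Connections and extensions}
Connections are algebraic. Over $\C$ they are the same as holomorphic connections, by GAGA. We write $\Hom$ and $\End$ for spaces of global homomorphisms, and $\sHom$ and $\sEnd$ for the corresponding sheaves.

\begin{Def}
Let $E$ be a vector bundle on a smooth projective $k$-variety $X$. For a commutative $k$-algebra $R$, let $\Conn(E)(R)$ be the set of $R$-linear connections on $E\otimes_k R$. Let $\Flat(E)(R)$ be the subset of those with zero curvature.
\end{Def}

Cohomology commutes with the flat base change $k\to R$. Hence $\Conn(E)$ is either empty or an affine space modelled on $H^0(\sEnd(E)\otimes\Omega^1_X)$, and $\Flat(E)$ is a closed subscheme of it.

On a curve $C$ with canonical bundle $K$, we use the following standard facts~\cite{At}.
\begin{itemize}
\item The Atiyah class of $E$ lies in $H^1(\sEnd(E)\otimes K)=\End(E)^*$. Its value on the identity is $\pm\deg E\in k$.
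\item In particular, a line bundle of degree $0$ has a connection, and one of degree $1$ has none.
\item The trace $H^1(K)\to k$ vanishes on \v{C}ech cocycles of exact forms, by the residue formula.
\end{itemize}

\begin{lem}\label{lem:lift}
Let $0\to E'\to E\to E''\to 0$ be an extension which is split over two open sets $U$ and $U'$ covering $X$. Suppose that $(e',e'')$ over $U$ is identified with $(e'+\varepsilon e'',e'')$ over $U'$. Fix connections $\nabla'$ on $E'$ and $\nabla''$ on $E''$. The connections on $E$ which preserve $E'$ and induce $\nabla'$ and $\nabla''$ correspond to the pairs $(u,u')$ of sections of $\sHom(E'',E')\otimes\Omega^1_X$, over $U$ and $U'$ respectively, such that
\[
u-u'=\nabla'\circ\varepsilon-\varepsilon\circ\nabla''\qquad\text{on } U\cap U'.
\]
The same holds over any $k$-algebra $R$.
\end{lem}

\begin{proof}
Over $U$ such a connection is $(e',e'')\mapsto(\nabla'e'+ue'',\nabla''e'')$, and over $U'$ it has the same form with $u'$. The two expressions agree if and only if $\nabla'(\varepsilon e'')+u'e''=ue''+\varepsilon\nabla''e''$ for all $e''$.
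\end{proof}

\subsection{Unstable bundles with a connection}
For the rest of this section, $C$ is a curve of genus $g\geq2$ with $C(k)$ infinite, and $H=H^0(K)$. Note that $k$ is infinite. Choose points $p,q,y\in C(k)$ with
\[
H^1(\cO(p+q))\neq0,\qquad h^0(\cO(p+y))=1 .
\]
If $g\geq3$, any $q$ will do. If $g=2$, define $q$ by $\cO(p+q)\cong K$. The second condition excludes at most one $y$.

We use two kinds of nontrivial line bundles of degree zero.
\begin{itemize}
\item The \emph{first kind} consists of the bundles $N=\cO(p-x)$, with $x\in C(k)\setminus\{p\}$. For these, $\dim\Hom(N,\cO(p))=1$.
\item The \emph{second kind} consists of the bundles $N=\cO(x-y)$, with $x\in C(k)\setminus\{p,y\}$. For these, $\Hom(N,\cO(p))=0$.
\end{itemize}
There are infinitely many isomorphism classes of each kind. Let $\cS$ be a finite set of pairwise non-isomorphic line bundles, consisting of $\cO$ and bundles of these two kinds. There is no nonzero homomorphism between distinct members of $\cS$.

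For each $N\in\cS$, choose a class $e_N\in\Ext^1(N,\cO(-q))$ such that
\begin{equation}\label{Eq:generic}
\sigma_*e_N\neq0\ \text{ in }\Ext^1(N,S)\qquad\text{for all }S\in\cS\text{ and all nonzero }\sigma\colon\cO(-q)\to S .
\end{equation}
Such a class exists. Indeed, $\Hom(\cO(-q),S)$ has dimension at most one. A nonzero $\sigma$ has torsion cokernel, so $\sigma_*$ is surjective, and its target is nonzero because $g\geq2$. Thus $e_N$ only has to avoid finitely many proper subspaces. Taking $S=\cO$ shows that $e_N\ne0$.

For $n\geq1$, an \emph{$n$-block} is a subset $\beta\subset\cS$ consisting of $n$ bundles of each kind. To it we attach two extensions
\begin{equation}\label{Eq:WG}
0\to\cO(-q)\to W_\beta\to\bigoplus_{N\in\beta}N\to0,\qquad
0\to\cO(p)\to G_\beta\to W_\beta\to0 .
\end{equation}
The first has class $(e_N)_{N\in\beta}$. The second is any nonsplit extension. One exists, since $\Ext^1(W_\beta,\cO(p))$ surjects onto $\Ext^1(\cO(-q),\cO(p))\neq0$. The bundle $G_\beta$ has degree $0$ and rank $2n+2$. Let $s\in H^0(G_\beta)$ be the canonical section of $\cO(p)$. It has a simple zero at $p$.

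\begin{lem}\label{lem:hom}
Let $\beta$ be a block.
\begin{enumerate}
\item $H^0(G_\beta)=ks$ and $\Hom(\cO(p),W_\beta)=0$.
\item $\Hom(G_\beta,S)=0$ for all $S\in\cS\setminus\beta$. In particular, $H^0(G_\beta^*)=0$.
\item $\End(W_\beta)=k$, and $\Hom(W_\beta,W_{\beta'})=0$ for every block $\beta'$ disjoint from $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate from~\eqref{Eq:WG}.

Let $S\in\cS$. If a map $W_\beta\to S$ restricts to $\sigma$ on $\cO(-q)$, then $\sigma_*e_N=0$ for $N\in\beta$. So~\eqref{Eq:generic} shows that every map $W_\beta\to S$ vanishes on $\cO(-q)$. Since also $\Hom(\cO(p),S)=0$, part (2) follows.

It also follows that a map $f\colon W_\beta\to W_{\beta'}$ sends $\cO(-q)$ to $\cO(-q)$, by some scalar $\lambda$. If $\beta\cap\beta'=\emptyset$, the induced map of quotients is zero. Then $\lambda e_N=0$, and so $\lambda=0$. If $\beta'=\beta$, the induced map is a scalar $\lambda_N$ on each $N$. Then $\lambda_Ne_N=\lambda e_N$, and so $\lambda_N=\lambda$. Hence $f$ in the first case, and $f-\lambda$ in the second, factors through a map $\bigoplus N\to\cO(-q)$. Such a map is zero for degree reasons.
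\end{proof}

\begin{lem}\label{lem:G}
Let $\beta$ be an $n$-block, and put $G=G_\beta$ and $T=H^0(G\otimes K(-p))\subset H^0(G\otimes K)$.
\begin{enumerate}
\item $G$ admits a connection $\nabla_0$.
\item We have $\nabla_0s\notin T$ and $\{\nabla s:\nabla\in\Conn(G)(k)\}=\nabla_0s+T$.
\item $T$ has dimension at least $n$, and codimension at least $n-1$ in $H^0(G\otimes K)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $W=W_\beta$.

(1) By Lemma~\ref{lem:hom}, an endomorphism of $G$ is the sum of a scalar and a map $f$ with image in $\cO(p)$. Since the extension does not split, $f$ vanishes on $\cO(p)$. The Atiyah class is represented by the differences of local connections, and we may choose these connections to preserve $\cO(p)$. The trace of the product of such a difference with $f$ is zero. The Atiyah class also vanishes on the identity, because $\deg G=0$. Hence it is zero.

(2) Near $p$, write $s=zs_0$, with $z$ a local parameter and $s_0(p)\neq0$. Then $\nabla_0s=s_0\,dz+z\nabla_0s_0$ does not vanish at $p$, so $\nabla_0s\notin T$.

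It remains to show that evaluation on $s$ maps $H^0(\sEnd(G)\otimes K)$ onto $T$. Consider the exact sequence
\[
0\to\sHom(W,G)\otimes K\to\sEnd(G)\otimes K\to G\otimes K(-p)\to0 .
\]
It suffices to show that the first map is injective on $H^1$. By Serre duality, this means that $\End(G)\to\Hom(G,W)$ is surjective. That holds because $\Hom(G,W)=\End(W)=k$, by Lemma~\ref{lem:hom}.

(3) Put $h=\dim\Hom(G,\cO(p))$. The $n$ quotients of $G$ of the first kind give $h\geq n$. The successive quotients $\cO(p)$, $\cO(-q)$ and $N\in\beta$ of $G$ give $h\leq1+2+n$. By Riemann--Roch, Serre duality and $H^0(G^*)=0$,
\[
\dim T=(2n+2)(g-2)+h,\qquad h^0(G\otimes K)=(2n+2)(g-1).
\]
So $\dim T\geq n$, and the codimension is $2n+2-h\geq n-1$.
\end{proof}

\subsection{Imposing linear conditions on a connection}
Let $V$ be a finite-dimensional vector space. The connections on $V\otimes\cO$ are the operators $d+A$ with $A\in\End(V)\otimes H$. For $\eta\in H^*$, we write $\eta(A)\in\End(V)$ for the contraction.

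\begin{Def}\label{Def:elementary}
An \emph{elementary condition} on $A$ is an equation
\[
\xi\bigl(\eta(A)v\bigr)=c,
\]
where $v\in V$, $\xi\in V^*$ and $\eta\in H^*$ are nonzero, $\xi(v)=0$, and $c\in k$.
\end{Def}

\begin{prop}\label{prop:curve}
Suppose given finitely many elementary conditions, indexed by $a\in I$. There are vector bundles $F_a$ on $C$, with subbundles $\iota_a\colon V\otimes\cO\hookrightarrow F_a$, and there is any desired finite number of pairwise non-isomorphic nontrivial line bundles $L$ of degree zero, with the following properties.
\begin{enumerate}
\item[(F1)] $\iota_a$ identifies $V$ with $H^0(F_a)$, and $H^0(F_a^*)=0$.
\item[(F2)] $\Hom(F_a,L)=\Hom(L,F_a)=0$ for each $a$ and each of the bundles $L$.
\item[(F3)] The connections on $F_a$ preserving $V\otimes\cO$ form an affine space. Restriction maps it affine-linearly onto the hyperplane defined by the $a$-th condition.
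\item[(F4)] Let $R$ be a $k$-algebra, and let $D_a\in\Conn(F_a)(R)$, for $a\in I$, be connections preserving $V\otimes\cO$. If $f\in\Hom(F_a,F_{a'})\otimes R$ satisfies $D_{a'}f=fD_a$, then $f=0$ when $a\neq a'$, and $f\in R\cdot\id$ when $a=a'$.
\end{enumerate}
Moreover, if the constants $c$ vary while the data $(v,\xi,\eta)$ stay fixed, then the pairs $(F_a,\iota_a)$ can be chosen to form algebraic families, with the bundles $L$ fixed.
\end{prop}

\begin{proof}
Put $n=g+\dim V\geq3$. Choose $\cS$ so that it contains pairwise disjoint $n$-blocks $\beta_a$, together with the desired number of further bundles $L$ of the second kind. Fix $a$, and let $(v,\xi,\eta,c)$ be the data of the $a$-th condition. Let $G=G_{\beta_a}$, and let $s$, $T$ and $\nabla_0$ be as above. Serre duality gives
\[
\Ext^1(G,V\otimes\cO)=\Hom\bigl(H^0(G\otimes K),V\bigr).
\]
The subspace $Hs\subset T$ has dimension $g$. By Lemma~\ref{lem:G}, we have $\dim(T/Hs)\geq\dim V$ and $\nabla_0s\notin T$, and there is a section $\tau\in H^0(G\otimes K)$ outside $T+k\nabla_0s$. Choose $w\in V$ with $\xi(w)=1$. Since $v\in\ker\xi$, there is a linear map $\varepsilon\colon H^0(G\otimes K)\to V$ such that
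\begin{equation}\label{Eq:eps}
\varepsilon(\omega s)=\eta(\omega)v\ \ (\omega\in H),\qquad
\varepsilon(T)=\ker\xi,\qquad
\varepsilon(\nabla_0s)=cw,\qquad
\varepsilon(\tau)=w .
\end{equation}
Let
\[
0\to V\otimes\cO\to F_a\to G\to0
\]
be the extension with class $\varepsilon$. We can take $\varepsilon$ to depend affine-linearly on $c$, which gives the last assertion of the proposition.

(F1) The connecting map sends $s$ to the nonzero element $v\otimes\eta$ of $V\otimes H^1(\cO)=V\otimes H^*$. Hence $H^0(F_a)=V$. The connecting map $V^*\to H^1(G^*)$ of the dual sequence is the transpose of $\varepsilon$. It is injective because $\varepsilon$ is surjective. Since $H^0(G^*)=0$, we get $H^0(F_a^*)=0$.

(F2) We have $H^0(L)=0$, and $\Hom(G,L)=0$ by Lemma~\ref{lem:hom}. So $\Hom(F_a,L)=0$. On the other hand, $F_a$ is an iterated extension of the bundles $\cO$, $\cO(p)$, $\cO(-q)$ and $N\in\beta_a$. None of these receives a nonzero map from $L$.

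(F3) Represent $\varepsilon$ by a \v{C}ech cocycle $\tilde\varepsilon$ for a cover by two affine open sets. By Lemma~\ref{lem:lift}, the connections $d+A$ on $V\otimes\cO$ and $\nabla$ on $G$ come from a connection on $F_a$ if and only if $(d+A)\tilde\varepsilon-\tilde\varepsilon\nabla$ has zero class in
\[
H^1\bigl(\sHom(G,V\otimes\cO)\otimes K\bigr)=\Hom\bigl(H^0(G),V\bigr).
\]
Since $H^0(G)=ks$, it is enough to evaluate this class on $s$. The result is the trace of the cocycle
\[
d(\tilde\varepsilon s)+A\,\tilde\varepsilon s-\tilde\varepsilon\,\nabla s .
\]
The first term has trace zero. By~\eqref{Eq:eps}, the second has trace $\eta(A)v$. The criterion is therefore
\[
\eta(A)v=\varepsilon(\nabla s).
\]
By Lemma~\ref{lem:G}(2) and~\eqref{Eq:eps}, as $\nabla$ varies the right-hand side runs over $cw+\ker\xi$. Thus $d+A$ extends to $F_a$ exactly when $\xi(\eta(A)v)=c$.

(F4) Suppose first that $R$ is a field. All the facts above are preserved by extension of the ground field, so we may assume that $R=k$. By (F1), $f$ preserves $V\otimes\cO$, and so it induces a horizontal map $\bar f\colon G_{\beta_a}\to G_{\beta_{a'}}$. By Lemma~\ref{lem:hom}, after subtracting a scalar from $f$ in the case $a=a'$, the image of $\bar f$ lies in $\cO(p)$.

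Suppose that $\bar f\neq0$. The second fundamental form of $\cO(p)\subset G_{\beta_{a'}}$ is $\cO$-linear and vanishes on the image of $\bar f$, so it is zero. This gives a connection on $\cO(p)$, which is impossible. Hence $\bar f=0$, and $f$ takes values in $V\otimes\cO$. As $H^0(F_a^*)=0$, we conclude that $f=0$.

For general $R$, the rule $f\mapsto D_{a'}f-fD_a$ defines a map of finite free $R$-modules
\[
M\otimes R\to H^0\bigl(\sHom(F_a,F_{a'})\otimes K\bigr)\otimes R,
\]
where $M=\Hom(F_a,F_{a'})$ if $a\neq a'$, and $M=\End(F_a)/k$ if $a=a'$. We have shown that it is injective over every residue field of $R$. Its maximal minors therefore generate the unit ideal, and so it is injective.
\end{proof}

\section{The universality theorem}\label{Sec:surface}

\subsection{Commuting matrices}
We begin by putting the equations of $Y$ in a convenient form.

\begin{lem}\label{lem:equations}
Every affine $k$-scheme $Y$ of finite type is isomorphic to a subscheme of some $\A^{2h}$, with coordinates $x_i,y_i$, defined by finitely many equations
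\begin{equation}\label{Eq:Y}
\ell_j(x_1,\dots,x_h,\,y_1,\dots,y_h,\,x_1y_1,\dots,x_hy_h)=c_j .
\end{equation}
Here the $\ell_j$ are nonzero linear forms on $k^{3h}$, and the linear system $\ell_j=c_j$ has a solution in $k^{3h}$.
\end{lem}

\begin{proof}
After introducing new coordinates for monomials, we may assume that $Y\subset\A^n$ is defined by nonzero polynomials of degree at most two. Write these as $\sum_{0\leq\mu,\nu\leq n}a_{\mu\nu}z_\mu z_\nu$, with $z_0=1$. Take variables $x_{\mu\nu}$ and $y_{\mu\nu}$ for $0\leq\mu,\nu\leq n$, and impose
\[
x_{00}=1,\qquad x_{\mu\nu}=x_{\mu0}\ \ (\nu\geq1),\qquad y_{\mu\nu}=x_{\nu0},\qquad \sum a_{\mu\nu}x_{\mu\nu}y_{\mu\nu}=0,
\]
with one equation of the last type for each polynomial. The resulting scheme is isomorphic to $Y$, through $z_\mu=x_{\mu0}$. To solve the linear system, take any $z\in k^n$, put $x_{\mu\nu}=z_\mu$ and $y_{\mu\nu}=z_\nu$, and set the last $h=(n+1)^2$ coordinates of $k^{3h}$ equal to zero.
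\end{proof}

Fix a presentation~\eqref{Eq:Y}. Let $V$ have basis $e_1,\dots,e_r$, where $r=6h+4$. Let $J$ be the shift given by $Je_i=e_{i+1}$ and $Je_r=0$. For $1\leq i\leq h$, put
\[
m_i=e_{3+3i},\qquad t_i=e_{3+3h+3i},\qquad\text{and let}\quad v=e_3+m_1+\dots+m_h .
\]
Define $N(x,y)\in\End(V)$ by
\[
N(x,y)e_3=\sum_ix_im_i,\qquad N(x,y)m_i=y_it_i,
\]
and let it kill the other basis vectors. Let $\xi_j\in V^*$ take on $Jm_i$, $Jt_i$ and $t_i$ the coefficients in $\ell_j$ of $x_i$, $y_i$ and $x_iy_i$ respectively, and let it vanish on the other basis vectors. Then $\xi_j\neq0$ and $\xi_j(v)=0$. We consider two affine subspaces of $\End(V)$:
\begin{align*}
\cP&=\{P:\ Pe_1=e_3,\ \ \xi_j(Pv)=c_j\text{ for all }j\},\\
\cQ&=\{J+N(x,y):\ (x,y)\in\A^{2h}\}.
\end{align*}
The space $\cP$ is nonempty, because $e_1$ and $v$ are linearly independent and the system $\ell_j=c_j$ is solvable.

\begin{prop}\label{prop:matrices}
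The scheme of commuting pairs $(P,Q)\in\cP\times\cQ$ is isomorphic to $Y$. On this scheme there is a morphism $\gamma$ to $\mathrm{GL}(V)$ such that
\[
Q=\gamma J\gamma^{-1},\qquad P=\gamma J^2\gamma^{-1}.
\]
\end{prop}

\begin{proof}
We work with points over a $k$-algebra $R$. Let $Q=J+N$, with $N=N(x,y)$. Since $N$ raises indices by at least three, $Q^r=0$, and the matrix $\gamma$ defined by $\gamma e_i=Q^{i-1}e_1$ is unitriangular. Thus $e_1$ is a cyclic vector for $Q$, and $Q=\gamma J\gamma^{-1}$. Moreover $Q^2e_1=e_3$. Hence a matrix $P$ commutes with $Q$ and satisfies $Pe_1=e_3$ if and only if $P=Q^2$.

The vector $Jv$ involves only indices congruent to $1$ modulo $3$, so $NJv=0$. Therefore
\[
Q^2v=J^2v+\sum_ix_iJm_i+\sum_iy_iJt_i+\sum_ix_iy_it_i .
\]
The vector $J^2v$ involves only indices congruent to $2$ modulo $3$, so every $\xi_j$ vanishes on it. The equations $\xi_j(Q^2v)=c_j$ are thus exactly the equations~\eqref{Eq:Y}.
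\end{proof}

Now let $C_1$ and $C_2$ be as in Theorem~\ref{Thm:main}, with canonical bundles $K_i$. Put $H_i=H^0(K_i)$, and fix nonzero forms $\omega_i\in H_i$. Define affine subspaces $\Lambda_i\subset\End(V)\otimes H_i$ by
\[
\Lambda_1=\{P\,\omega_1+\id\otimes\lambda_1:\ P\in\cP,\ \lambda_1\in H_1\},\qquad
\Lambda_2=\{Q\,\omega_2+\id\otimes\lambda_2:\ Q\in\cQ,\ \lambda_2\in H_2\}.
\]
All matrices in $\cP$ and $\cQ$ have $(1,1)$-entry zero. Hence $\Lambda_1\cong\cP\times H_1$ and $\Lambda_2\cong\cQ\times H_2$.

\begin{lem}\label{lem:elementary}
Each $\Lambda_i$ is defined by finitely many elementary conditions.
\end{lem}

\begin{proof}
Extend $\omega_i$ to a basis of $H_i$. Let $M=\eta(A)$, where $\eta$ belongs to the dual basis. The following functions of $M$ have the form $\xi(Mv')$ with $\xi(v')=0$:
\begin{itemize}
\item the off-diagonal entries $M_{ab}$;
\item the expressions $(e_a^*-e_{a+1}^*)\bigl(M(e_a+e_{a+1})\bigr)=M_{aa}-M_{a+1,a+1}+M_{a,a+1}-M_{a+1,a}$;
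\item the expressions $\xi_j(Mv)$.
\end{itemize}
If $\eta$ is not the vector dual to $\omega_i$, we set all the functions of the first two types equal to zero. This says that $M$ is scalar.

Now let $\eta$ be dual to $\omega_i$. For $i=1$, we prescribe the off-diagonal entries of the first column and the values $\xi_j(Mv)=c_j$. This defines $\cP+k\cdot\id$. For $i=2$, we require the off-diagonal entries to agree with those of $J$, except in the positions occupied by the variables of $N(x,y)$. We also set the functions of the second type equal to $-1$. No variable is adjacent to the diagonal, so this defines $\cQ+k\cdot\id$.
\end{proof}

\subsection{The bundle and its connections}
Let $I_1$ and $I_2$ be disjoint sets indexing the conditions of Lemma~\ref{lem:elementary} for $\Lambda_1$ and $\Lambda_2$. We apply Proposition~\ref{prop:curve} to both curves. On $C_1$ this gives bundles $F_a$ for $a\in I_1$ and line bundles $L_b$ for $b\in I_2$. On $C_2$ it gives bundles $F_b$ for $b\in I_2$ and line bundles $L_a$ for $a\in I_1$. On $X=C_1\times C_2$, put
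\[
B_1=\bigoplus_{a\in I_1}F_a\boxtimes L_a,\qquad B_2=\bigoplus_{b\in I_2}L_b\boxtimes F_b .
\]

Cover $C_2$ by two affine open sets $U$ and $U'$. For $a\in I_1$, choose $\theta_a\in\Gamma(U\cap U',L_a)$ with nonzero class in $H^1(L_a)$. This is possible since $C_2$ has genus at least $2$. Let
\[
0\to B_1\to E_1\to V\otimes\cO_X\to0
\]
be the extension which is split over $C_1\times U$ and $C_1\times U'$ and has the cocycle $(\iota_a\otimes\theta_a)_{a\in I_1}$. Define an extension $E_2$ of $V\otimes\cO_X$ by $B_2$ in the same way, with the roles of the curves exchanged. Our bundle is the fibre product
\[
E=E_1\times_{V\otimes\cO_X}E_2 .
\]
It is an extension of $V\otimes\cO_X$ by $B_1\oplus B_2$. Below, $R$ is an arbitrary $k$-algebra, and we omit pullbacks to $X$ from the notation.

\begin{lem}\label{lem:split}
Every $R$-linear connection on $E_i$ preserves $B_i$. An $R$-linear connection on $E$ is the same as a pair of such connections on $E_1$ and $E_2$ which induce the same connection on $V\otimes\cO_X$. It is flat if and only if both members of the pair are flat.
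\end{lem}

\begin{proof}
We have $\Omega_X^1=K_1\oplus K_2$. By the K\"unneth formula, if $H^0(M_1)=H^0(M_2)=0$, then $H^0\bigl((M_1\boxtimes M_2)\otimes\Omega^1_X\bigr)=0$. By (F1) and (F2), this applies to each summand of $B_1^*$, $B_2^*$, $\sHom(B_1,B_2)$ and $\sHom(B_2,B_1)$. So the second fundamental form of $B_i$ vanishes, both in $E_i$ and in $E$. A connection on $E$ thus descends to $E_1=E/B_2$ and to $E_2=E/B_1$. The remaining assertions follow from the embedding $E\subset E_1\oplus E_2$.
\end{proof}

\begin{prop}\label{prop:flat}
The set $\Flat(E_1)(R)$ is in bijection, naturally in $R$, with the set of collections consisting of
\begin{itemize}
\item forms $A_i\in\End(V)\otimes H_i\otimes R$, for $i=1,2$;
\item connections $D_a\in\Conn(F_a)(R)$ and $\delta_a\in\Conn(L_a)(R)$, for $a\in I_1$;
\item sections $w_a$ and $w_a'$ of $\End(V)\otimes L_a\otimes K_2\otimes R$ over $U$ and $U'$ respectively, for $a\in I_1$,
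\end{itemize}
which satisfy
\begin{gather}
D_a\circ\iota_a=\iota_a\circ(d+A_1),\label{Eq:a}\\
w_a-w_a'=\id\otimes\delta_a(\theta_a)-\theta_aA_2,\label{Eq:b}\\
A_1\wedge A_2+A_2\wedge A_1=0,\label{Eq:c}\\
A_1\wedge w_a+w_a\wedge A_1=0,\qquad A_1\wedge w'_a+w'_a\wedge A_1=0.\label{Eq:d}
\end{gather}
The induced connection on $V\otimes\cO_X$ is $d+A_1+A_2$. A collection satisfying only \eqref{Eq:a} and~\eqref{Eq:b} still defines a connection on $E_1$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:split} and~\ref{lem:lift}, a connection on $E_1$ consists of a connection $d+A_1+A_2$ on $V\otimes\cO_X$, a connection $\nabla_B$ on $B_1$, and a pair $(u,u')$.

We first describe $\nabla_B$. Each $F_a$ has a connection by (F3), and we fix a connection $\delta_a^0$ on each $L_a$. Since $\Hom(L_a,L_{a'})=0$ for $a\neq a'$, the K\"unneth formula gives a unique expression
\[
\nabla_B=\bigoplus_a\,(D_a\otimes1+1\otimes\delta_a^0)+\Phi,
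\]
where $D_a\in\Conn(F_a)(R)$ and
\[
\Phi\in\bigoplus_{a,a'}\Hom(F_a,F_{a'})\otimes H^0(L_a^*\otimes L_{a'}\otimes K_2)\otimes R .
\]

Write $u=u_1+u_2$ and $u'=u_1'+u_2'$ according to $\Omega_X^1=K_1\oplus K_2$. The $K_1$-component of the equation in Lemma~\ref{lem:lift} is
\[
u_1-u_1'=\bigl((D_a\circ\iota_a-\iota_a\circ(d+A_1))\otimes\theta_a\bigr)_a .
\]
Here the $a$-th component of $u_1$ lies in $\Hom(V,H^0(F_a\otimes K_1))\otimes\Gamma(U,L_a)\otimes R$, and similarly for $u_1'$. The class of $\theta_a$ is nonzero, so this equation forces~\eqref{Eq:a}. It then forces $u_1=u_1'=0$, because $H^0(L_a)=0$. Conversely, \eqref{Eq:a} and $u_1=u_1'=0$ imply the equation.

By~\eqref{Eq:a}, each $D_a$ preserves $V\otimes\cO$. The curvature of $\nabla_B$ is the covariant derivative of $\Phi$ along $C_1$, taken with respect to the $D_a$. Expand $\Phi$ in bases of the spaces $H^0(L_a^*\otimes L_{a'}\otimes K_2)$. Then (F4) shows that $\nabla_B$ is flat if and only if $\Phi$ is diagonal and its entries lie in $\id\otimes H_2\otimes R$. Equivalently,
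\[
\nabla_B=\bigoplus_a(D_a\otimes1+1\otimes\delta_a)\qquad\text{with }\delta_a\in\Conn(L_a)(R).
\]

Assume that $\nabla_B$ has this form. By (F1), we can write $u_2=(\iota_aw_a)_a$ and $u_2'=(\iota_aw'_a)_a$, for unique $w_a$ and $w_a'$ as in the statement. The $K_2$-component of the equation in Lemma~\ref{lem:lift} is then~\eqref{Eq:b}. This proves the last assertion of the proposition.

Two blocks of the curvature remain. The curvature of $V\otimes\cO_X$ is the left-hand side of~\eqref{Eq:c}. Over $C_1\times U$, the off-diagonal block is $\nabla_Bu+u\wedge(A_1+A_2)$. A $2$-form pulled back from a curve is zero. So, by~\eqref{Eq:a}, the $a$-th component of this block is
\[
\iota_a\,(A_1\wedge w_a+w_a\wedge A_1).
\]
The same holds over $C_1\times U'$. Since $\iota_a$ is injective, these components vanish exactly when~\eqref{Eq:d} holds.
\end{proof}

The symmetric statement holds for $E_2$.

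\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Since $H^1(L_a\otimes K_2)=0$, the difference map
\[
\Gamma(U,L_a\otimes K_2)\oplus\Gamma(U',L_a\otimes K_2)\to\Gamma(U\cap U',L_a\otimes K_2)
\]
is surjective. Fix a $k$-linear right inverse. Applying it entry by entry to the right-hand side of~\eqref{Eq:b} gives a particular solution $(\hat w_a,\hat w_a')$, natural in $R$. Every solution is uniquely of the form
\[
(\hat w_a+\phi_a,\ \hat w'_a+\phi_a),\qquad \phi_a\in\End(V)\otimes H^0(L_a\otimes K_2)\otimes R .
\]
We make the same choices for $b\in I_2$.

The spaces $\Lambda_1$ and $\Lambda_2$ are nonempty, so we may choose $k$-points $A_i\in\Lambda_i$. By (F3), equation~\eqref{Eq:a} and its analogue for $E_2$ can be solved, and we have just solved~\eqref{Eq:b}. So $E$ admits a connection, by Proposition~\ref{prop:flat} and Lemma~\ref{lem:split}.

We now list the data of a point of $\Flat(E)(R)$, using the same two results.

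First, by (F3), equation~\eqref{Eq:a} and its analogue can be solved exactly when $A_1\in\Lambda_1(R)$ and $A_2\in\Lambda_2(R)$. Thus
\[
A_1=P\,\omega_1+\id\otimes\lambda_1,\qquad A_2=Q\,\omega_2+\id\otimes\lambda_2,
\]
with $P\in\cP(R)$, $Q\in\cQ(R)$ and arbitrary $\lambda_i\in H_i\otimes R$. The maps in (F3) are surjective affine-linear maps defined over $k$. Choosing splittings identifies the solutions $D_a$ and $D_b$ with the $R$-points of a fixed affine space. The connections $\delta_a$ and $\delta_b$ are arbitrary, and they also range over a fixed affine space.

Second, equation~\eqref{Eq:c} says that $PQ=QP$. By Proposition~\ref{prop:matrices}, this means that $(P,Q)\in Y(R)$.

Third, equation~\eqref{Eq:d} says that $w_a$ and $w_a'$ commute with $P$. The particular solutions $\hat w_a$ and $\hat w_a'$ are linear combinations of the matrices $\id$ and $Q$, so they commute with $P$. Hence~\eqref{Eq:d} holds exactly when $\phi_a$ commutes with $P$. Write $Z(M)\subset\End(V)$ for the centralizer of a matrix $M\in\End(V)$. By Proposition~\ref{prop:matrices}, the condition on $\phi_a$ is
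\[
\gamma^{-1}\phi_a\gamma\in Z(J^2)\otimes H^0(L_a\otimes K_2)\otimes R .
\]
In the same way, the condition on $\phi_b$ is
\[
\gamma^{-1}\phi_b\gamma\in Z(J)\otimes H^0(L_b\otimes K_1)\otimes R .
\]
These are the $R$-points of fixed vector spaces.

Altogether, we have a bijection $\Flat(E)(R)\cong Y(R)\times R^m$, natural in $R$, where $m$ does not depend on $R$. The theorem follows from Yoneda's lemma.
\end{proof}

\subsection{Applications}

\begin{Cor}
Let $X$ be a product of two complex projective curves of genus at least $2$, and let $E$ range over the vector bundles on $X$ with vanishing Atiyah class. Then $\Flat(E)$ has, for suitable $E$, any prescribed singularity of finite type over $\C$, up to a smooth factor. It can be everywhere nonreduced. The space $\Flat(E)(\C)$ can have the homotopy type of any finite simplicial complex, including the empty one.
\end{Cor}

\begin{proof}
Only the last assertion needs comment. Given a complex with $n$ vertices, let $Y\subset\{\sum z_i=1\}\subset\A^n$ be the union of the complex affine spans of its faces. The finite intersections of these spans are the spans of the corresponding intersections of faces. So $Y(\C)$ has the homotopy type of the complex, by the nerve theorem.
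\end{proof}

\begin{Rem}
For any field extension $k'/k$, the bundle $E$ of Theorem~\ref{Thm:main} has a flat connection over $k'$ if and only if $Y(k')\neq\emptyset$. Taking $k=\mathbb R$ and $Y=\operatorname{Spec}\C$, we get a real bundle with a real connection and a complex flat connection, but with no real flat connection.
\end{Rem}

\begin{proof}[Proof of Theorem~\ref{Thm:family}]
The set $Z$ is a finite union of locally closed affine subvarieties. Let $Y$ be their disjoint union. Embed $Y$ in some $\A^n$, with equations of degree at most two, so that the first $d$ coordinates give the map $Y\to\A^d$. For $t\in k^d$, the fibre $Y_t$ is presented by the equations in the proof of Lemma~\ref{lem:equations}, together with
\[
x_{\mu0}=t_\mu\qquad(1\leq\mu\leq d).
\]
The associated linear system is solvable for every $t$, since $z$ was arbitrary in that proof.

The forms $\ell_j$ do not depend on $t$, and the constants $c_j$ are affine-linear in $t$. So only the constants of the elementary conditions vary. By the last assertion of Proposition~\ref{prop:curve}, the pairs $(F_a,\iota_a)$ form algebraic families over $\A^d$. Keeping the line bundles and the cocycles $\theta$ fixed, we obtain a vector bundle on $X\times\A^d$. By the proof of Theorem~\ref{Thm:main}, each $E_t$ has a connection, and $\Flat(E_t)$ is the product of $Y_t$ with an affine space. It is nonempty exactly when $t\in Z$.
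\end{proof}

\subsection{Curves of low genus}

\begin{proof}[Proof of Theorem~\ref{Thm:low}]
We may assume that $C_2$ has genus at most $1$. If $C_2=\mathbb P^1$, then $E$ is trivial on each fibre of the projection to $C_1$, since it has a connection. So $E$ is pulled back from $C_1$. As $H^0(K_2)=0$, every connection on $E$ is pulled back as well. Hence $\Flat(E)=\Conn(E)$ is an affine space.

Now let $C_2=\C/\Gamma$, with coordinate $z$. A connection on $E$ is a pair $(\nabla_1,D)$. Here $\nabla_1$ belongs to the affine space $\mathcal A$ of partial connections along $C_1$, and $D$ is a covariant derivative along $\partial/\partial z$. The connection is flat if and only if $D$ commutes with $\nabla_1$.

Fix one such $D$. Its flow $\varphi_z$, for $z\in\C$, is a holomorphic one-parameter group of automorphisms of $E$ covering the translations of $C_2$. It acts on $\mathcal A$ by affine transformations. Let $G_0$ be the image of $\Aut(E)$ in the affine group of $\mathcal A$. This is a closed algebraic subgroup. The action of $\varphi_z$ lies in its normalizer $G_1$, and it lies in $G_0$ when $z\in\Gamma$. We thus get a holomorphic homomorphism
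\[
\C/\Gamma\to G_1/G_0 .
\]
The quotient of a linear algebraic group by a closed normal subgroup is affine~\cite[Theorem~6.8]{Bo}. So this homomorphism is trivial, and every $\varphi_z$ acts through $G_0$.

Differentiating at $z=0$, we find $f_0\in\End(E)$ such that $D_0=D-f_0$ commutes with every $\nabla_1\in\mathcal A$. The flat connections on $E$ are therefore the pairs $(\nabla_1,D_0+f)$ with $f\in\End(E)$ and $[\nabla_1,f]=0$. Scaling $f$ to zero is a deformation retraction of $\Flat(E)(\C)$ onto the nonempty affine space $\mathcal A$.
\end{proof}

\section{Open questions and remarks}\label{Sec:final}

Theorem~\ref{Thm:main} gives examples in every dimension at least two. Indeed, projective space has no nonzero $1$-forms, so pulling $E$ back to $X\times\mathbb P^n$ changes neither $\Conn(E)$ nor $\Flat(E)$.

The rank of our bundles grows with the size of the equations of $Y$, and we have not tried to minimize it. It would be interesting to know which schemes occur in a fixed rank, when the surface is allowed to vary. One can also ask whether the factor $\A^m$ can be removed on surfaces without global $1$-forms.

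Our hypothesis on rational points excludes number fields, by Faltings' theorem. It is used to supply the line bundles of Section~\ref{Sec:curves}. We have not determined for which curves over a number field the conclusion of Theorem~\ref{Thm:main} holds.

We end with the earlier work that is closest to ours. Testing for a connection by pairing an obstruction class with endomorphisms goes back to Atiyah's proof of Weil's theorem~\cite{At}, and Lemma~\ref{lem:G}(1) is an instance of that argument. Crawley-Boevey~\cite{CB} applied the method to systems of bundles on curves. Biswas and Heu studied connections preserving a filtration~\cite{BH13}, and they showed that an extension of two flat bundles on a curve need not be flat~\cite{BH14}. Proposition~\ref{prop:curve} can be viewed as prescribing the obstruction behind that phenomenon. The reduction to quadratic equations in Lemma~\ref{lem:equations} is a standard device. Kapovich and Millson~\cite{KM} proved a universality theorem for the representation varieties of Artin groups, and Vakil~\cite{Va} established Murphy's law for many moduli spaces in algebraic geometry. In Theorem~\ref{Thm:main} the variety, and with it the fundamental group, stays fixed. The universality appears among the flat connections on a single vector bundle.

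\end{document}
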